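\documentclass[12pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[authoryear]{natbib}
\usepackage{lmodern,mathtools,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hT}{\widehat{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Sharp Adaptive Estimation at a Point\\ for Every Range of Smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A function of unknown smoothness is to be estimated at a point in Gaussian white noise. Lepski and Spokoiny (1997) found the exact asymptotic price of adaptation when the smoothness is at most two. I determine it for every compact range of smoothness, and for anisotropic H\"older classes in every dimension. One estimator attains the optimal constant on every class other than the smoothest. The result follows from a finite-sample bound which reduces adaptation over a collection of convex classes to comparisons between pairs of classes. The optimal recovery formula behind the known sharp results turns out to be false in general. In three applications, I show that it fails at even integer smoothness and under anisotropy, and I compute the correction.
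\end{abstract}

\section{Introduction}
A statistician who estimates a regression function at a point rarely knows how smooth the function is. It might have one derivative or four, and it might be smoother in one covariate than in another. The statistician may then want an \textit{adaptive estimator}, a single procedure that performs well on each class in a scale of smoothness classes. \citet{L90} showed that adaptation costs a logarithmic factor in the rate of convergence. Many procedures attain the resulting rate, so the choice among them depends on the constant in front of it. I study the best possible constant.

Earlier work gives partial answers. \citet{LS97} found the constant in one dimension for ranges of smoothness that end at or below two. \citet{T98} found it for Sobolev classes. \citet{KT01} gave a general scheme for scales of classes whose optimal recovery kernels satisfy certain regularity conditions. In these results the constant comes from a \textit{single-class} problem, which asks how large a function in the class can be at the point of interest when its $L^2$ norm is small. For general convex classes \citep{CL05} and anisotropic H\"older classes \citep{K14}, the price of adaptation is known only up to constant factors. To my knowledge, the constant has remained open for unrestricted ranges of H\"older smoothness and for anisotropic scales.

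In this paper, I solve both problems. I cover the two usual definitions of smoothness, one through the Taylor remainder and one through a H\"older condition on derivatives. Call an estimator \textit{rate-adaptive} if it attains the minimax exponent on every class in the scale. Proposition \ref{prop:main} gives, for each class other than the smoothest, a constant that no rate-adaptive estimator can improve. It also gives one estimator that attains all of these constants at once.

The estimator is built from pairs of classes. Assign a risk tolerance to each class. For each ordered pair, I construct an affine estimate that is unlikely to be too low under the first class or too high under the second. The estimator is the max-min of this array. Proposition \ref{prop:pair} shows that the least attainable multiple of the tolerances is given, up to explicit remainder terms, by a maximum over pairs. This holds for any linear functional and any finite collection of convex classes with a common element. The classes need not be nested or symmetric, and optimal kernels need not be known.

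I evaluate the constant in three applications. For Taylor classes, the single-class formula is correct if and only if the smoothness is not an even integer. At smoothness two, the correct constant is larger by the factor $2^{1/5}$. For H\"older classes on the line, the single-class formula also fails at smoothness two. For anisotropic classes it can fail at non-integer smoothness as well, and I give a closed form when all smoothness indices are at most one.

Two qualifications apply. First, the limits are taken for each fixed class in the scale. On the smoothest classes, the estimator attains the minimax rate up to a logarithmic factor, and I make no claim about the constant. Second, the constant is the value of a convex variational problem, which does not always have a closed form.

The proofs draw on three literatures. The first connects affine estimation with moduli of continuity and their scaling \citep{DL92,D94}. The form of the extremal functions for Taylor classes goes back to \citet{LSh71}. The second studies unions of convex classes. \citet{CL04,CL05} use between-class moduli and pairwise affine estimates, and \citet{JN20} combine such estimates through maxima and minima. I use the same building blocks, with intercepts chosen so that no constant factor is lost. The third concerns adaptation itself. My lower bound is a version of the two-point arguments of \citet{L90} and \citet{BL96}, and one preliminary bound composes kernels as in \citet{GL09}.

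Section \ref{sec:example} explains in an example why smoothness two is a barrier. Section \ref{sec:problem} sets up the decision problem, and Section \ref{sec:procedure} constructs the estimator. Section \ref{sec:asymptotic} derives the constant, which Section \ref{sec:applications} evaluates. Section \ref{sec:conclusion} closes the paper. All proofs are in the appendix.

\section{Example Setting}\label{sec:example}
This section is informal. Suppose that $f$ is observed in white noise of level $\eps$, and consider the class of functions that lie within $x^2$ of a straight line. Suppose also that the estimator must converge at a faster polynomial rate on a smoother class. At a function $g$ in the smoother class, it can then make large errors only with polynomially small probability. It must therefore behave as though the truth were $g$ whenever $\|f-g\|\le\delta$, where $\delta$ is a specific multiple of $\eps\sqrt{\log(1/\eps)}$. The price of adaptation is the largest value of $|f(0)-g(0)|$ among such pairs.

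The single-class calculation takes $g=0$ and $f(x)=(A-x^2)_+$. Since $\|f\|^2=(16/15)A^{5/2}$, the resulting error is $A=(15\delta^2/16)^{2/5}$.

Once the range of smoothness extends beyond two, however, the smoother class contains $g(x)=x^2$. The function $f(x)=\max\{A-x^2,x^2\}$ lies within $x^2$ of the constant $A$, and
\[
 f(x)-g(x)=(A-2x^2)_+,\qquad \|f-g\|^2=\frac{16}{15\sqrt2}A^{5/2}.
\]
The same $\delta$ now hides an error that is larger by the factor $2^{1/5}$. Thus, the constant depends on how the classes overlap. The results below show that pairs of this kind are the only obstruction.

\section{Decision Problem}\label{sec:problem}
Let $D=[-1/2,1/2]^d$, and write $\|\cdot\|$ for the $L^2$ norm. The statistician observes
\[
 Y(k)=\ip{f}{k}+\eps W(k),\qquad k\in L^2(D),
\]
where $W$ is a centered Gaussian process with covariance $\ip{k}{k'}$. The target is $Tf=f(0)$. Fix $p\ge1$. Let $\xi$ be standard normal with distribution function $\Phi$, and let $\|\xi\|_p=(\E|\xi|^p)^{1/p}$.

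\subsection{Optimality Criterion}
Let $F_1,\dots,F_N$ be convex classes with a common element. The risk of $\hT$ on $F_i$ is
\[
 R_i(\hT)=\sup_{f\in F_i}\bigl(\E_f|\hT-Tf|^p\bigr)^{1/p}.
\]
Given tolerances $\psi\in(0,\infty)^N$, the least attainable multiple of $\psi$ is
\[
 c^*(\psi)=\inf_{\hT}\max_i R_i(\hT)/\psi_i .
\]
The \textit{between-class modulus} is
\[
 \omega_{ij}(\delta)=\sup\{|Tf-Tg|: f\in F_i,\ g\in F_j,\ \|f-g\|\le\delta\},
\]
with $\omega_{ij}(\delta)=0$ for $\delta<0$.

\subsection{Smoothness Scales}
For $b>0$, let $m(b)=\lceil b\rceil-1$. For a continuous function $f$ on a box, define
\[
 [f]_{j,b}=\sup_{x,\ t\ne0}\frac{|\partial_j^{m(b)}f(x+te_j)-\partial_j^{m(b)}f(x)|}{|t|^{b-m(b)}},
\]
where both points lie in the box. The value is infinite if the derivative does not exist. Fix $0<\beta_*<\beta^*<\infty$ and $0<L_*\le L^*<\infty$. Classes are indexed by
\[
 \nu=(\beta,L)\in B=[\beta_*,\beta^*]^d\times[L_*,L^*]^d.
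\]
I consider two scales.
\begin{itemize}
 \item \textit{Taylor scale} ($d=1$). The class $F_\nu$ consists of the measurable $f$ such that $|f(x)-P(x)|\le L|x|^\beta$ on $D$ for some polynomial $P$ of degree less than $\beta$.
 \item \textit{H\"older scale} ($d\ge1$). The class $F_\nu$ consists of the continuous $f$ on $D$ such that $[f]_{j,\beta_j}\le L_j$ for all $j\in[d]=\{1,\dots,d\}$.
\end{itemize}
No bound on $\sup|f|$ is imposed. Write $R_\nu$ and $\omega_{\nu\nu'}$ for the risks and moduli, and let
\[
 \gamma(\beta)=\frac{2}{2+\sum_j1/\beta_j},\qquad \Lambda(\nu)=\prod_jL_j^{1/\beta_j},\qquad \ell=\log(1/\eps).
\]
The minimax rate on $F_\nu$ is $\eps^{\gamma(\beta)}$. An estimator is \textit{rate-adaptive} if $R_\nu=O(\eps^{\gamma(\beta)-\eta})$ as $\eps\to0$ for every $\nu\in B$ and $\eta>0$.

\section{Proposed Procedure}\label{sec:procedure}
\subsection{General Characterization}
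For tolerances $\psi$ and a shift $\tau\in\R$, define
\[
 c(\psi,\tau)=\max_{i,j}\frac{\omega_{ij}\bigl(\eps(\lambda_{ij}+\tau)\bigr)}{\psi_i+\psi_j},
 \qquad \lambda_{ij}=\sqrt{2p\,|\log(\psi_i/\psi_j)|}.
\]

\begin{proposition}[Pairwise characterization]\label{prop:pair}
Let $\tau>0$ satisfy $\tau^2\ge2\log N$. Then
\[
 \frac{\Phi(\tau/2)^{1/p}}{1+e^{-\tau^2/(2p)}}\,c(\psi,-\tau)\ \le\ c^*(\psi)\ \le\ \Bigl(1+\frac{\|\xi\|_p}{\tau}\Bigr)c(\psi,2\tau).
\]
If $c(\psi,2\tau)\le1$, there are $k_{ij}\in L^2(D)$ and $b_{ij}\in\R$ such that
\begin{equation}\label{eq:estimator}
 \hT=\max_i\min_j\{Y(k_{ij})+b_{ij}\}
\end{equation}
satisfies $R_i(\hT)\le(1+\|\xi\|_p/\tau)\psi_i$ for every $i$.
\end{proposition}
\begin{proof}See Appendix \ref{app:pair}.\end{proof}

Both prefactors tend to one as $\tau$ grows. When two tolerances differ by a power of $\eps$, the quantity $\lambda_{ij}$ has order $\sqrt\ell$, so $\tau$ can grow while remaining negligible next to $\lambda_{ij}$.

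\begin{remark}[Other functionals]
The proof uses only convexity and linearity. It applies to any linear functional $T$, and to any model in which a linear image of $f$ in a Hilbert space is observed, with $\|f-g\|$ read as the distance between the images.
\end{remark}

\subsection{Tolerances for a Smoothness Scale}
Let $B_\eps$ consist of the points of $B$ each of whose coordinates is either an endpoint of its interval or a multiple of $1/\lceil\ell^2\rceil$. For $\nu\in B_\eps$, set
\begin{equation}\label{eq:psi}
 \psi_\nu=\max_{\nu'\in B_\eps:\ \gamma(\beta')\ge\gamma(\beta)}
 \omega_{\nu\nu'}\Bigl(\eps\sqrt{2p\{\gamma(\beta')-\gamma(\beta)\}\ell}+3\eps\ell^{1/4}\Bigr).
\end{equation}
In each pair, the class with the slower rate absorbs the whole discrepancy.

\begin{proposition}[Risk on the grid]\label{prop:grid}
In either scale, for small $\eps$ there is an estimator $\hT^*$ of the form \eqref{eq:estimator} such that, for all $\nu\in B_\eps$,
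\[
 R_\nu(\hT^*)\le(1+\|\xi\|_p\,\ell^{-1/4})\psi_\nu,\qquad \psi_\nu\le C\sqrt\ell\,\eps^{\gamma(\beta)}.
\]
Here $C$ depends only on $B$ and $p$.
\end{proposition}
\begin{proof}See Appendix \ref{app:grid}.\end{proof}

\section{Asymptotic Results}\label{sec:asymptotic}
For a proper subset $J\subsetneq[d]$, let $\beta^J$ equal $\beta_j$ in the coordinates $j\in J$ and $\beta^*$ in the others. The relevant competitors of $F_\nu$ turn out to be the classes $F_{(\beta^J,L)}$. Each gives rise to a variational problem.

In the Taylor scale, the only proper subset is $J=\varnothing$. Define
\begin{equation}\label{eq:VT}
 V_\varnothing(\beta)=\inf\{I(P):P(0)=1,\ \deg P\le\beta\},\qquad
 I(P)=\int_\R\bigl(|P(x)|-|x|^\beta\bigr)_+^2\,dx,
\end{equation}
where $P$ is a polynomial. Note that $\deg P=\beta$ is allowed.

In the H\"older scale, let $\cH$ be the set of continuous $u$ on $\R^d$ with $[u]_{j,\beta_j}\le1$ for all $j$. Let $\cC_J$ consist of those $v\in\cH$ that have the form
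\[
 v(x)=v_0(x_J)+\sum_{j\notin J:\ \beta_j\in\mathbb N}c_jx_j^{\beta_j},\qquad x_J=(x_j)_{j\in J}.
\]
Define
\begin{equation}\label{eq:VH}
 V_J(\beta)=\inf\Bigl\{\int_{\R^d}(u-v)^2:\ u\in\cH,\ v\in\cC_J,\ u(0)-v(0)=1\Bigr\}.
\end{equation}

\begin{proposition}[Between-class moduli]\label{prop:moduli}
In either scale, $0<V_J(\beta)<\infty$, and the following statements hold.
\begin{enumerate}
 \item[(i)] For $\nu'=(\beta^J,L)$ and every $\delta>0$,
 \[
 \omega_{\nu\nu'}(\delta)\ge\{\Lambda(\nu)\delta^2/V_J(\beta)\}^{\gamma(\beta)/2}.
 \]
 \item[(ii)] Let $\delta_n\to0$, and let $\nu_n\to\nu$ and $\nu_n'\to\nu'$ in $B$. Suppose that $m(\beta_{n,j})=m(\beta_j)$ for all $j$ and that $\gamma(\beta')>\gamma(\beta)$. Then, with $J=\{j:\beta_j'\le\beta_j\}$,
 \[
 \limsup_{n\to\infty}\frac{\omega_{\nu_n\nu_n'}(\delta_n)}{\{\Lambda(\nu_n)\delta_n^2\}^{\gamma(\beta_n)/2}}\le V_J(\beta)^{-\gamma(\beta)/2}.
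 \]
\end{enumerate}
\end{proposition}
\begin{proof}See Appendix \ref{app:moduli}.\end{proof}

I can now state the main result.

\begin{proposition}[Sharp adaptive constant]\label{prop:main}
In either scale, define
\[
 \kappa(\nu)=\max_{J\subsetneq[d]}\left[\frac{2p\,\{\gamma(\beta^J)-\gamma(\beta)\}\,\Lambda(\nu)}{V_J(\beta)}\right]^{\gamma(\beta)/2}.
\]
The estimator $\hT^*$ is rate-adaptive. For every $\nu\in B$ with $\beta\ne(\beta^*,\dots,\beta^*)$ and every rate-adaptive estimator $\hT$,
\[
 \lim_{\eps\to0}\frac{R_\nu(\hT^*)}{\{\eps^2\log(1/\eps)\}^{\gamma(\beta)/2}}
 \ =\ \kappa(\nu)\ \le\
 \liminf_{\eps\to0}\frac{R_\nu(\hT)}{\{\eps^2\log(1/\eps)\}^{\gamma(\beta)/2}}.
\]
\end{proposition}
\begin{proof}See Appendix \ref{app:main}.\end{proof}

The lower bound holds class by class. An estimator that improves on $\kappa(\nu)$ for even one $\nu$ must lose a power of $\eps$ on another class.

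\section{Applications}\label{sec:applications}
I now compare $\kappa(\nu)$ with the single-class formula
\[
 \kappa^\circ(\nu)=\left[\frac{2p\,\{\gamma(\beta^\varnothing)-\gamma(\beta)\}\,\Lambda(\nu)}{V^\circ(\beta)}\right]^{\gamma(\beta)/2}.
\]
Here $V^\circ$ is defined by requiring $\deg P<\beta$ in \eqref{eq:VT}, or $v=0$ in \eqref{eq:VH}. It is the least squared norm of a function in the unit class with value one at the origin. Throughout this section, $\beta\ne(\beta^*,\dots,\beta^*)$.

\subsection{Returning to the Taylor Classes}
\begin{proposition}[Even integers]\label{prop:taylor}
In the Taylor scale, $\kappa(\nu)>\kappa^\circ(\nu)$ if $\beta$ is an even integer, and $\kappa(\nu)=\kappa^\circ(\nu)$ otherwise. Moreover,
\[
 V_\varnothing(\beta)=\frac{4\beta^2}{(\beta+1)(2\beta+1)}\quad(\beta<2),\qquad
 V_\varnothing(2)=\frac{V^\circ(2)}{\sqrt2}=\frac{16}{15\sqrt2}.
\]
\end{proposition}
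\begin{proof}See Appendix \ref{app:taylor}.\end{proof}

At $\beta=2$, this gives $\kappa/\kappa^\circ=2^{1/5}\approx1.149$. The pair in Section \ref{sec:example} is therefore least favorable.

\subsection{H\"older Classes on the Line}
\begin{proposition}[One-dimensional H\"older classes]\label{prop:holder}
In the H\"older scale with $d=1$, $\kappa(\nu)=\kappa^\circ(\nu)$ unless $\beta$ is an even integer. At $\beta=2$, $\kappa(\nu)>1.04\,\kappa^\circ(\nu)$.
\end{proposition}
\begin{proof}See Appendix \ref{app:holder}.\end{proof}

Thus, the single-class formula fails for the class of functions with a bounded second derivative whenever the scale contains a smoother class.

\subsection{Anisotropic Classes}
\begin{proposition}[Closed form under anisotropy]\label{prop:aniso}
In the H\"older scale, if $\beta_j\le1$ for all $j$, then
\[
 V_J(\beta)=2^{-\sum_{j\in J}1/\beta_j}\,V^\circ(\beta),\qquad
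 V^\circ(\beta)=\frac{2^{d+1}\prod_j\Gamma(1+1/\beta_j)}{\Gamma(3+\sum_j1/\beta_j)}.
\]
\end{proposition}
\begin{proof}See Appendix \ref{app:holder}.\end{proof}

A competitor that remains rough in the directions $J$ has a smaller rate advantage, but it doubles the effective H\"older constants in those directions. The second effect can dominate. For example, take $d=2$, $\beta^*=1$, and $\beta=(1/2,1/2)$. The rate advantage is $1/6$ for $J=\varnothing$ and $1/15$ for $J=\{1\}$, while $V_{\{1\}}=V^\circ/4$. Hence $\kappa/\kappa^\circ=(8/5)^{1/6}$.

\section{Conclusion}\label{sec:conclusion}
This paper determines the exact asymptotic price of pointwise adaptation over any compact range of Taylor or anisotropic H\"older smoothness. The price is set by pairs of classes, and a max-min of affine estimates attains it. The single-class formula is correct when the least favorable function in the smoother class can be taken to be zero. It fails when a polynomial of even degree, or a function of fewer variables, hides a larger error.

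\clearpage
\appendix
\begin{center}\Large Supplemental Appendix\end{center}

\section{Proofs}
The letter $C$ denotes a constant that depends only on $B$ and $p$ and may change between appearances.

\subsection{Proof of Proposition \ref{prop:pair}}\label{app:pair}
\paragraph{Upper bound.} Multiplying $\psi$ by a constant leaves every $\lambda_{ij}$ unchanged, so it suffices to prove the last assertion. Suppose that $c(\psi,2\tau)\le1$, and let
\[
 z_{ij}=\tau+\sqrt{2p\log_+(\psi_j/\psi_i)}.
\]
Fix an ordered pair $(i,j)$, and put $\delta=\eps(z_{ij}+z_{ji})=\eps(\lambda_{ij}+2\tau)$. The convex sets
\[
 \{(f-g,t):f\in F_i,\ g\in F_j,\ t\le Tf-Tg\},\qquad \{(h,t):\|h\|<\delta,\ t>\psi_i+\psi_j\}
\]
are disjoint, and the second is open. The Hahn--Banach theorem gives $(k,\alpha)\ne0$ with $\alpha\ge0$ and
\[
 \sup_{f\in F_i,\,g\in F_j}\{\alpha(Tf-Tg)-\ip{k}{f-g}\}\le\alpha(\psi_i+\psi_j)-\delta\|k\|.
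\]
The left side is nonnegative because the classes intersect. Hence $\alpha>0$, and I normalize $\alpha=1$. Set $k_{ij}=k$, $\sigma_{ij}=\eps\|k\|$, and
\[
 a=\sup_{f\in F_i}\{Tf-\ip{k}{f}\},\qquad a'=\sup_{g\in F_j}\{\ip{k}{g}-Tg\}.
\]
Then $0\le a+a'\le\psi_i+\psi_j-\sigma_{ij}(z_{ij}+z_{ji})$. In particular, $a$ and $a'$ are finite and
\begin{equation}\label{eq:sigma}
 \sigma_{ij}\le\max\{\psi_i,\psi_j\}/\tau.
\end{equation}
Let $b_{ij}=a-\psi_i+\sigma_{ij}z_{ij}$ and $S_{ij}=Y(k_{ij})+b_{ij}$. Write $\eps W(k_{ij})=\sigma_{ij}\xi_{ij}$ with $\xi_{ij}$ standard normal. Then
\begin{align*}
 S_{ij}-Tf&\ge-\psi_i-\sigma_{ij}(-\xi_{ij}-z_{ij})&&\text{when the truth is }f\in F_i,\\
 S_{ij}-Tf&\le\psi_j+\sigma_{ij}(\xi_{ij}-z_{ji})&&\text{when the truth is }f\in F_j.
\end{align*}
For every $i$, the estimator \eqref{eq:estimator} satisfies $\min_jS_{ij}\le\hT\le\max_jS_{ji}$. Thus, for $f\in F_i$,
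\[
 (|\hT-Tf|-\psi_i)_+^p\le\sum_j\bigl\{\sigma_{ij}^p(-\xi_{ij}-z_{ij})_+^p+\sigma_{ji}^p(\xi_{ji}-z_{ij})_+^p\bigr\}.
\]
For $z\ge0$, a change of variables gives $\E(\xi-z)_+^p\le\frac12e^{-z^2/2}\|\xi\|_p^p$. Also,
\[
 e^{-z_{ij}^2/2}\le e^{-\tau^2/2}\min\{1,\psi_i/\psi_j\}^p.
\]
By \eqref{eq:sigma}, the expectation of the sum is at most $Ne^{-\tau^2/2}(\|\xi\|_p\psi_i/\tau)^p$. Since $Ne^{-\tau^2/2}\le1$, Minkowski's inequality gives the claim.

\paragraph{Lower bound.} Suppose that $R_i(\hT)\le c\psi_i$ for all $i$. Take a pair with $\psi_i\ge\psi_j$ and $\lambda=\lambda_{ij}\ge\tau$. Let $f\in F_i$ and $g\in F_j$ satisfy $r=\|f-g\|/\eps\le\lambda-\tau$. Under $f$, the log likelihood ratio of $f$ to $g$ is $N(r^2/2,r^2)$. The event $E$ on which it is at most $r(r+\tau)/2$ therefore has probability at least $\Phi(\tau/2)$. Minkowski's inequality on $E$ and a change of measure give
\begin{align*}
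 |Tf-Tg|\,\Phi(\tau/2)^{1/p}
 &\le(\E_f|\hT-Tf|^p)^{1/p}+(\E_f[|\hT-Tg|^p1_E])^{1/p}\\
 &\le c\psi_i+e^{r(r+\tau)/(2p)}c\psi_j.
\end{align*}
Now $r(r+\tau)\le\lambda^2-\tau^2$ and $e^{\lambda^2/(2p)}\psi_j=\psi_i$. The right side is thus at most $c\psi_i(1+e^{-\tau^2/(2p)})$. Taking the supremum over $f$, $g$, and the pair proves the bound.

\subsection{Proof of Proposition \ref{prop:grid}}\label{app:grid}
Fix a $C^\infty$ kernel $K$ supported in $[-1,1]$, with $\int K=1$ and $\int y^iK(y)\,dy=0$ for integers $1\le i\le\beta^*$. For $S\subseteq[d]$ and bandwidths $t=(t_j)$, define
\[
 K_t^S\varphi(x)=\int\varphi\Bigl(x+\sum_{j\in S}t_jy_je_j\Bigr)\prod_{j\in S}K(y_j)\,dy_j,\qquad K_t=K_t^{[d]},
\]
where $K_t^\varnothing$ is the identity. These operators commute and increase the supremum norm by at most a factor $C$. Taylor's theorem, applied one coordinate at a time, and the Cauchy--Schwarz inequality give
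\begin{equation}\label{eq:kernel}
 |\varphi-K_t^S\varphi|\le C\sum_{j\in S}[\varphi]_{j,b_j}t_j^{b_j},\qquad
 |K_t\varphi(x)|\le\frac{C\,\|\varphi\|_{L^2(x+\prod_j[-t_j,t_j])}}{(t_1\cdots t_d)^{1/2}}
\end{equation}
for $0<b_j\le\beta^*$, wherever the averaging window lies in the domain.

\begin{lemma}[Rates]\label{lem:rates}
Uniformly over $\nu,\nu'\in B$ with $\gamma(\beta')\ge\gamma(\beta)$, for all small $\delta$,
\[
 \omega_{\nu\nu}(\delta)\ge C^{-1}\delta^{\gamma(\beta)},\qquad\omega_{\nu\nu'}(\delta)\le C\delta^{\gamma(\beta)}.
\]
\end{lemma}
\begin{proof}
Put $A=\delta^{\gamma(\beta)}$, $t_j=A^{1/\beta_j}$, and $t_j'=A^{1/\beta_j'}$. Then $\delta=A(\prod_jt_j)^{1/2}$ and $\prod_jt_j'\ge\prod_jt_j$.

Let $\chi$ be smooth and compactly supported, with $\chi(0)=1$. Its seminorms $[\chi]_{j,b}$ are bounded over $b\le\beta^*$. For a small fixed $a>0$, the function $aA\chi(x_1/t_1,\dots,x_d/t_d)$ belongs to $F_\nu$ in either scale and has norm at most $\delta$. Comparing it with zero gives the first bound.

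For the second bound, let $g=f-f'$ with $f\in F_\nu$, $f'\in F_{\nu'}$, and $\|g\|\le\delta$. In the Taylor scale, $g$ is within $2L^*|x|^\beta$ of a polynomial of degree less than $\beta^*$. Hence $|g(0)|\le|K_tg(0)|+Ct^\beta\le CA$. In the H\"older scale, write
\[
 g=(1-K_{t'})(1-K_t)f-(1-K_t)(1-K_{t'})f'+K_tg+(1-K_t)K_{t'}g.
\]
By \eqref{eq:kernel}, each term is at most $CA$ in absolute value at the origin.
\end{proof}

Lemma \ref{lem:rates} and \eqref{eq:psi} give $C^{-1}\eps^{\gamma(\beta)}\le\psi_\nu\le C\sqrt\ell\,\eps^{\gamma(\beta)}$. Consequently, for small $\eps$ and all grid points with $\gamma(\beta')\ge\gamma(\beta)$,
\[
 \lambda_{\nu\nu'}\le\sqrt{2p\{\gamma(\beta')-\gamma(\beta)\}\ell+C\log\ell}\le\sqrt{2p\{\gamma(\beta')-\gamma(\beta)\}\ell}+\ell^{1/4}.
\]
With $\tau=\ell^{1/4}$, definition \eqref{eq:psi} now gives $c(\psi,2\tau)\le1$. The grid has $N\le C\ell^{4d}$ points, so $\tau^2\ge2\log N$ for small $\eps$. Proposition \ref{prop:pair} applies.

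\subsection{Proof of Proposition \ref{prop:moduli}}\label{app:moduli}
Write $\gamma=\gamma(\beta)$ and $m_j=m(\beta_j)$. For $A>0$, consider the dilation
\begin{equation}\label{eq:dilation}
 \varphi\mapsto A\varphi(x_1/h_1,\dots,x_d/h_d),\qquad h_j=(A/L_j)^{1/\beta_j}.
\end{equation}
It turns unit smoothness constants into $L_j$ and multiplies squared norms on $\R^d$ by $A^{2/\gamma}/\Lambda(\nu)$. When all $L_j=1$, it preserves $\cH$ and $\cC_J$.

\paragraph{Part (i).} In the H\"older scale, take a feasible pair $(u,v)$ in \eqref{eq:VH} with finite objective. After dilation and restriction to $D$, the function $u$ belongs to $F_\nu$. The function $v$ belongs to $F_{(\beta^J,L)}$, because in any direction $j\notin J$ with $\beta_j<\beta^*$ it is a polynomial of degree less than $\beta^*$.

In the Taylor scale, take a feasible $P$ with $I(P)<\infty$. Write $P=P_0+cx^\beta$, where $\deg P_0<\beta$ and the second term is absent unless $\beta$ is an integer. Finiteness of $I(P)$ forces $|c|\le1$. Set
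\[
 v=-cx^\beta,\qquad u=\operatorname{sign}(P)\,(|P|-|x|^\beta)_++v.
\]
Then $|u-P_0|\le|x|^\beta$, $u(0)-v(0)=1$, and $\|u-v\|^2=I(P)$. Again the dilations of $u$ and $v$ belong to $F_\nu$ and $F_{(\beta^*,L)}$.

In both scales, choosing $A=\{\Lambda(\nu)\delta^2/\|u-v\|^2\}^{\gamma/2}$ gives $\omega_{\nu\nu'}(\delta)\ge A$. Optimizing over the pair proves (i). It also shows that $V_J>0$, since the modulus is finite for small $\delta$ by Lemma \ref{lem:rates}. A smooth bump, or $P=1$, shows that $V_J<\infty$.

\paragraph{Part (ii): rescaling.} Take any $f_n\in F_{\nu_n}$ and $f_n'\in F_{\nu_n'}$ with $\|f_n-f_n'\|\le\delta_n$. Put
\[
 A_n=\{\Lambda(\nu_n)\delta_n^2\}^{\gamma(\beta_n)/2},\qquad h_{n,j}=(A_n/L_{n,j})^{1/\beta_{n,j}}.
\]
Let $u_n(x)=f_n(h_{n,1}x_1,\dots,h_{n,d}x_d)/A_n$, and define $v_n$ from $f_n'$ in the same way. These functions are defined on boxes $D_n$ that exhaust $\R^d$, and $g_n=u_n-v_n$ satisfies $\|g_n\|_{L^2(D_n)}\le1$. By Lemma \ref{lem:rates}, $g_n(0)$ is bounded. After passing to a subsequence and changing signs, it suffices to show that
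\begin{equation}\label{eq:goal}
 g_n(0)\to a>0\quad\text{implies}\quad a^{2/\gamma}V_J(\beta)\le1.
\end{equation}
I pass to further subsequences without comment.

\paragraph{Part (ii): Taylor scale.} Here $\beta'>\beta$. There are polynomials $P_n$ of degree less than $\beta^*$ such that
\[
 |g_n(x)-P_n(x)|\le|x|^{\beta_n}+L^*A_n^{-1}h_n^{\beta_n'}|x|^{\beta_n'}.
\]
The right side converges to $|x|^\beta$ locally uniformly. The $P_n$ are therefore bounded in $L^2[-1,1]$ and converge to a polynomial $P$ with $P(0)=a$. Fatou's lemma gives $I(P)\le1$, which forces $\deg P\le\beta$. The polynomial $P(a^{1/\beta}x)/a$ is feasible in \eqref{eq:VT} and has objective $a^{-2/\gamma}I(P)$. This proves \eqref{eq:goal}.

\paragraph{Part (ii): H\"older scale.} Abbreviate $[\varphi]_{j,n}=[\varphi]_{j,\beta_{n,j}}$. I use the following compactness facts.

\begin{lemma}[Compactness]\label{lem:compact}
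Let $\varphi_n$ be continuous on boxes that exhaust $\R^d$. Suppose that on each cube, $[\varphi_n]_{j,n}$ is bounded in $n$ for every $j$.
\begin{enumerate}
 \item[(a)] If $\varphi_n$ is bounded in $L^2$ on each cube, a subsequence converges locally uniformly.
 \item[(b)] There are polynomials $P_n$, of degree at most $m_j$ in each $x_j$, such that $\varphi_n-P_n$ is bounded on each cube.
\end{enumerate}
Moreover, for any single direction $j$:
\begin{enumerate}
 \item[(c)] If continuous functions $\varphi_n$ converge uniformly to $\varphi$ on a cube, then $[\varphi]_{j,\beta_j}\le\liminf_n[\varphi_n]_{j,n}$ on that cube.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), \eqref{eq:kernel} with unit bandwidths shows that the sequence is locally bounded. On a segment in direction $j$, the function $\varphi_n$ differs by a bounded amount from its Taylor polynomial of degree $m_j$ about any point of the segment. That polynomial is therefore bounded, and so are its coefficients. Thus, the derivatives of order at most $m_j$ in direction $j$ are locally bounded and are equicontinuous along such segments. In particular, $\varphi_n$ is equicontinuous in each variable, uniformly in the others. The Arzel\`a--Ascoli theorem gives (a).

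For (c), take a subsequence attaining the lower limit, which may be assumed finite. The same argument gives convergence in $C^{m_j}$ on each segment, and the H\"older inequality passes to the limit.

For (b), let $\Pi_j$ be Lagrange interpolation in $x_j$ at $0,\dots,m_j$, and put $P_n=\Pi_1\cdots\Pi_d\varphi_n$. Then
\[
 \varphi_n-P_n=\sum_j\Pi_1\cdots\Pi_{j-1}(1-\Pi_j)\varphi_n.
\]
Each $(1-\Pi_j)\varphi_n$ is locally bounded, since $1-\Pi_j$ annihilates the Taylor polynomial in direction $j$.
\end{proof}

The lemma also applies when the exponents do not vary with $n$. Applying (c) to Riemann sums shows that an integral of translates of $\varphi$ against a continuous, compactly supported weight has seminorm at most that of $\varphi$ times the $L^1$ norm of the weight.

\smallskip\noindent\textit{Step 1: A limit for the difference.} Choose $\theta>1$ so close to one that
\[
 \theta/\beta_j'<1/\beta_j\quad(j\notin J),\qquad\theta\sum_j1/\beta_j'<\sum_j1/\beta_j.
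\]
Put $t_{n,j}=A_n^{\theta/\beta_{n,j}'}/h_{n,j}$. Then
\[
 t_{n,j}\to0\quad(j\in J),\qquad t_{n,j}\to\infty\quad(j\notin J),\qquad\prod_jt_{n,j}\to\infty,
\]
and for every $j$,
\begin{equation}\label{eq:seminorms}
 [u_n]_{j,n}\le1,\qquad[v_n]_{j,\beta_{n,j}'}\,t_{n,j}^{\beta_{n,j}'}\le L^*A_n^{\theta-1}\to0.
\end{equation}
Since $t_{n,j}h_{n,j}\to0$, all averages below are defined on $\frac12D_n$ for large $n$. Let $M_n=K_{t_n}^{[d]\setminus J}$, $\bar u_n=M_nu_n$, and $w_n=u_n-\bar u_n$. Then
\[
 w_n=g_n-M_ng_n+(v_n-M_nv_n).
\]
The last term tends to zero uniformly by \eqref{eq:kernel} and \eqref{eq:seminorms}. The Cauchy--Schwarz inequality in the coordinates outside $J$ gives
\[
 |M_ng_n(x)|^2\le C\Bigl(\prod_{j\notin J}t_{n,j}\Bigr)^{-1}\int g_n(x_J,y)^2\,dy,
\]
so $M_ng_n\to0$ in $L^2$ on every cube. At the origin, \eqref{eq:kernel} and \eqref{eq:seminorms} give
\[
 M_ng_n(0)=K_{t_n}g_n(0)+M_n(1-K_{t_n}^J)(u_n-v_n)(0)\to0.
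\]
All seminorms $[w_n]_{j,n}$ are bounded. By Lemma \ref{lem:compact}, $w_n$ converges locally uniformly to a function $g$ with finite seminorms $[g]_{j,\beta_j}$ and
\[
 g(0)=a,\qquad\|g\|_{L^2(\R^d)}\le1.
\]
Apply \eqref{eq:kernel} to $g$, let $|x|\to\infty$, and then let the bandwidths tend to zero. This shows that $g$ vanishes at infinity. It remains to find $v\in\cC_J$ with $g+v\in\cH$.

\smallskip\noindent\textit{Step 2: Directions outside $J$.} Fix $j\notin J$, and let $\zeta_n=\partial_j^{m_j+1}\bar u_n$. Differentiating the kernel shows that $\zeta_n$ is obtained from $\bar u_n$ by replacing $K$ in coordinate $j$ with $(-t_{n,j})^{-m_j-1}K^{(m_j+1)}$. This kernel annihilates polynomials of degree at most $m_j$. Hence
\[
 |\zeta_n|\le Ct_{n,j}^{\beta_{n,j}-m_j-1}\le C,\qquad[\zeta_n]_{i,n}\le Ct_{n,j}^{-m_j-1}\to0\quad(i\in[d]).
\]
By Lemma \ref{lem:compact}, $\zeta_n$ converges locally uniformly to a bounded function that is a polynomial on every line parallel to an axis. The limit is therefore a constant $c_j$. The first bound shows that $c_j=0$ unless $\beta_j=m_j+1$.

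Put $q_j(x)=c_jx_j^{m_j+1}/(m_j+1)!$. On each cube, $[\bar u_n-q_j]_{j,n}\to0$. Since $w_n+q_j=u_n-(\bar u_n-q_j)$, Lemma \ref{lem:compact}(c) gives
\begin{equation}\label{eq:outside}
 [g+q_j]_{j,\beta_j}\le1.
\end{equation}
Translating $q_j$ changes it by a polynomial of degree at most $m_j$, so \eqref{eq:outside} also holds with $g$ replaced by any translate of $g$. Sending the translate to infinity gives $[q_j]_{j,\beta_j}\le1$.

\smallskip\noindent\textit{Step 3: Directions in $J$.} If $J=\varnothing$, set $v_0=0$. Otherwise write $x=(x_J,y)$, and let $\mu_n$ be the kernel of $M_n$. For fixed $y$,
\[
 r_n^y:=\bar u_n(\cdot,y)-\bar u_n(\cdot,0)=\int u_n(\cdot,y')\{\mu_n(y'-y)-\mu_n(y')\}\,dy'.
\]
The bandwidths of $\mu_n$ diverge, so the weight in braces tends to zero in $L^1$. Thus $[r_n^y]_{j,n}\to0$ for $j\in J$.

By Lemma \ref{lem:compact}(a) and (b) in the variables $x_J$, there are polynomials $P_n$, of degree at most $m_j$ in each $x_j$, such that $u_n(\cdot,0)-P_n$ converges locally uniformly to some $u_0$. Put $v_0=u_0-g(\cdot,0)$. For each fixed $y$,
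\[
 u_n(\cdot,y)-P_n-r_n^y=w_n(\cdot,y)-w_n(\cdot,0)+u_n(\cdot,0)-P_n\ \to\ g(\cdot,y)+v_0.
\]
Lemma \ref{lem:compact}(c) gives
\begin{equation}\label{eq:inside}
 [g+v_0]_{j,\beta_j}\le1\qquad(j\in J).
\end{equation}
Letting $|y|\to\infty$ gives $[v_0]_{j,\beta_j}\le1$ for $j\in J$.

\smallskip\noindent\textit{Step 4: Conclusion.} Let $v=v_0+\sum_{j\notin J}q_j$. In each coordinate direction, at most one of these summands varies. Hence $v\in\cC_J$, and $u=g+v\in\cH$ by \eqref{eq:outside} and \eqref{eq:inside}. Apply \eqref{eq:dilation} with $A=1/a$ and all $L_j=1$. The resulting pair is feasible in \eqref{eq:VH} and has objective at most $a^{-2/\gamma}$. This proves \eqref{eq:goal}.

\subsection{Proof of Proposition \ref{prop:main}}\label{app:main}
Fix $\nu\in B$, and write $\gamma=\gamma(\beta)$ and $\rho_\eps=(\eps^2\ell)^{\gamma/2}$.

\paragraph{Upper bound.} Obtain $\nu_\eps\in B_\eps$ by rounding each $\beta_j$ down and each $L_j$ up. Integers are not changed by rounding, so $m(\beta_{\eps,j})=m(\beta_j)$ for small $\eps$. Since $D$ has unit side length, $F_\nu\subseteq F_{\nu_\eps}$. Also, $\gamma(\beta_\eps)=\gamma+O(\ell^{-2})$. Proposition \ref{prop:grid} gives
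\[
 R_\nu(\hT^*)\le(1+o(1))\psi_{\nu_\eps}=O(\sqrt\ell\,\eps^\gamma).
\]
In particular, $\hT^*$ is rate-adaptive.

Take any sequence $\eps_n\to0$. Let $\nu_n=\nu_{\eps_n}$, let $\nu_n'$ attain the maximum in \eqref{eq:psi}, and let $\delta_n$ be the corresponding argument of the modulus. Along a subsequence, $\nu_n'\to\nu'$ with $\gamma(\beta')\ge\gamma$, and
\[
 \frac{\delta_n^2}{\eps_n^2\log(1/\eps_n)}\to2p\{\gamma(\beta')-\gamma\},\qquad\delta_n^{\gamma(\beta_n)-\gamma}\to1.
\]
If $\gamma(\beta')=\gamma$, Lemma \ref{lem:rates} gives $\psi_{\nu_n}/\rho_{\eps_n}\to0$. Otherwise $J=\{j:\beta_j'\le\beta_j\}$ is a proper subset of $[d]$, and $\gamma(\beta')\le\gamma(\beta^J)$. Proposition \ref{prop:moduli}(ii) gives
\[
 \limsup_n\frac{\psi_{\nu_n}}{\rho_{\eps_n}}\le\left[\frac{2p\{\gamma(\beta')-\gamma\}\Lambda(\nu)}{V_J(\beta)}\right]^{\gamma/2}\le\kappa(\nu).
\]
The original sequence was arbitrary, so $\limsup_{\eps\to0}R_\nu(\hT^*)/\rho_\eps\le\kappa(\nu)$.

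\paragraph{Lower bound.} Let $\hT$ be rate-adaptive, and suppose that $R_\nu(\hT)\le c\rho_\eps$ along a sequence $\eps\to0$, where $c>0$. Fix $J$ with $\gamma(\beta^J)>\gamma$, and fix $0<b<\gamma(\beta^J)-\gamma$. Apply Proposition \ref{prop:pair} to the two classes $F_\nu$ and $F_{(\beta^J,L)}$, with
\[
 \psi=(c\rho_\eps,\ \eps^{\gamma+b}),\qquad\tau=\ell^{1/4}.
\]
Rate-adaptivity gives $c^*(\psi)\le1$ for small $\eps$ in the sequence. Moreover, $\psi_2/\psi_1\to0$ and $(\lambda_{12}-\tau)^2\sim2pb\ell$. The lower bound in Proposition \ref{prop:pair} and Proposition \ref{prop:moduli}(i) imply
\[
 c\ge\{2pb\,\Lambda(\nu)/V_J(\beta)\}^{\gamma/2}.
\]
Let $b$ increase to $\gamma(\beta^J)-\gamma$, and maximize over $J$, to obtain $c\ge\kappa(\nu)$. This bound applies to $\hT^*$ as well, so its normalized risk converges to $\kappa(\nu)$.

\subsection{Proof of Proposition \ref{prop:taylor}}\label{app:taylor}
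The functional $I$ is convex and invariant under $P(x)\mapsto P(-x)$. Both $V_\varnothing$ and $V^\circ$ can therefore be computed over even polynomials. The two feasible sets then coincide unless $\beta$ is an even integer.

For $\beta<2$, the only candidate is $P=1$, and integration gives the stated value. For $\beta=2$, a candidate with finite objective has the form $P=1-cx^2$ with $-1<c\le1$, and
\[
 I(P)=\int\{1-(1+c)x^2\}_+^2\,dx=\frac{16}{15\sqrt{1+c}}.
\]
The choice $c=0$ gives $V^\circ(2)$, and the choice $c=1$ gives $V_\varnothing(2)$.

Now let $\beta$ be any even integer. On polynomials of degree less than $\beta$, the functional $I$ is continuous and coercive. Hence $V^\circ$ is attained by an even polynomial $P_0$ of degree at most $\beta-2$. The polynomial $P_c=(1-cx^2)P_0$ is feasible in \eqref{eq:VT}. For small $|c|$, the integrands of $I(P_c)$ are supported in a common compact set, and
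\[
 \frac{d}{dc}I(P_c)\Big|_{c=0}=-2\int x^2|P_0(x)|\bigl(|P_0(x)|-|x|^\beta\bigr)_+\,dx<0.
\]
Thus $V_\varnothing(\beta)<V^\circ(\beta)$.

\subsection{Proofs of Propositions \ref{prop:holder} and \ref{prop:aniso}}\label{app:holder}
Averaging a feasible pair in \eqref{eq:VH} over all sign changes of the coordinates preserves feasibility and does not increase the objective. It also removes the odd powers from $v$. If no $\beta_j$ is an even integer and $J=\varnothing$, then $v$ becomes a constant, which can be subtracted from both functions. In that case $V_\varnothing=V^\circ$.

\paragraph{Proposition \ref{prop:holder}.} The first assertion has just been shown. Let $\beta=2$. An even $u\in\cH$ with $u(0)=1$ satisfies $u(x)\ge1-x^2/2$, so
\[
 V^\circ(2)\ge\int(1-x^2/2)_+^2\,dx=\frac{16\sqrt2}{15}.
\]
Next consider the continuously differentiable function
\[
 g(x)=\begin{cases}1-\frac34x^2,&|x|\le1/\sqrt3,\\[2pt]\frac14\bigl(4/\sqrt3-|x|\bigr)_+^2,&|x|>1/\sqrt3.\end{cases}
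\]
Almost everywhere, $-3/2\le g''\le1/2$. Hence $v=x^2/4$ and $u=g+v$ are feasible, and
\[
 V_\varnothing(2)\le\int g^2=2\left(\frac{203}{240\sqrt3}+\frac{9\sqrt3}{80}\right)=\frac{71\sqrt3}{90}.
\]
Therefore $\kappa/\kappa^\circ\ge\{96\sqrt2/(71\sqrt3)\}^{2/5}>1.04$.

\paragraph{Proposition \ref{prop:aniso}.} After averaging, $v$ depends only on $x_J$. The difference $u-v$ has H\"older constant at most two in the directions in $J$, and at most one in the other directions. Moving from the origin one coordinate at a time gives
\[
 |u(x)-v(x)|\ge\Bigl(1-2\sum_{j\in J}|x_j|^{\beta_j}-\sum_{j\notin J}|x_j|^{\beta_j}\Bigr)_+.
\]
Equality holds for
\[
 v(x)=\sum_{j\in J}|x_j|^{\beta_j},\qquad u(x)=\max\Bigl\{1-\sum_j|x_j|^{\beta_j},\ v(x)\Bigr\}.
\]
This pair is feasible because pointwise maxima preserve H\"older constants of order at most one. Rescaling the coordinates in $J$ produces the factor $2^{-\sum_{j\in J}1/\beta_j}$. Finally, Dirichlet's integral gives
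\[
 V^\circ(\beta)=\int_{\R^d}\Bigl(1-\sum_j|x_j|^{\beta_j}\Bigr)_+^2dx=\frac{2^{d+1}\prod_j\Gamma(1+1/\beta_j)}{\Gamma(3+\sum_j1/\beta_j)}.
\]

\end{document}
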